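\documentclass[11pt]{article}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}{Question}
\newtheorem*{repA}{Theorem \ref{finite_thm}}
\newtheorem*{repB}{Theorem \ref{infinite_thm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\UT}{UT}

\begin{document}
\title{\textbf{Finding Hidden Subgroups of Nilpotent Groups \\ in Quantum Polynomial Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
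We study the hidden subgroup problem for nilpotent groups. For finite groups of any fixed nilpotency class, we give a polynomial time quantum algorithm with no condition on the primes dividing the order. We then give a polynomial time algorithm for every finitely generated nilpotent group, where the hidden subgroup may have infinite index and need not be normal. Both algorithms separate the subgroup from its complement one central layer at a time. The last two sections discuss finite extensions and remaining questions.
\end{abstract}

\section{Introduction}
Let $G$ be a group and let $H \leq G$. A function $f$ on $G$ \emph{hides} $H$ if $f(x)=f(y)$ holds exactly when $xH=yH$. The \emph{hidden subgroup problem} for $G$ asks for generators of $H$, given an oracle that evaluates $f$ on superpositions. For abelian groups one solves it by sampling characters that are trivial on $H$ and separate the other elements from it. The problem is thus an algorithmic form of subgroup separability in which the subgroup is not known in advance.

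The abelian case underlies the algorithms of Shor and Kitaev for factoring and discrete logarithms \cite{Kitaev,Shor}, and much work has gone into deciding which other groups admit a polynomial time solution. Polynomially many queries suffice in every finite group \cite{EHK}, but the computation that follows the queries may take exponential time. For dihedral groups, which are tied to lattice problems \cite{Regev}, Kuperberg gave a subexponential algorithm \cite{Kup05}. Since dihedral $2$-groups are nilpotent, the natural question for nilpotent groups is whether polynomial time suffices when the class is bounded.

Earlier results on this question are of two kinds. The first kind allows all primes and restricts the structure of the group. Bacon, Childs and van Dam treated $\F_p^r \rtimes \F_p$ for fixed $r$ \cite{BCvD}. Ivanyos, Sanselme and Santha treated all groups of class two \cite{ISS}, and Ivanyos and Santha treated certain semidirect products of abelian $p$-groups of bounded class \cite{IS}. The second kind restricts the primes. Solvable groups of bounded exponent and bounded derived length are covered by \cite{FIMSS}, and Imran and Ivanyos gave an algorithm for nilpotent groups of bounded class whose order has only bounded prime factors \cite{II}. For infinite groups, Kuperberg gave a polynomial time algorithm for subgroups of arbitrary index in $\Z^k$ \cite{Kup25}. To our knowledge, the problem has remained open for finite groups of class three, and also for finitely generated nilpotent groups.

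This article solves the problem for finite groups of every fixed class and for all finitely generated nilpotent groups. For the latter we use a bound from the proof of the effective subgroup separability theorem of Der\'e and Pengitore \cite{DP}, which has a similar outline. They follow a subgroup along a central series, bound its intersections with the terms of the series polynomially, and separate it in a congruence quotient once the obstruction lies in a single abelian layer. The difficulty in running this argument on a hidden subgroup is that $f$ does not descend to the quotients involved.

We fix some terminology before stating the results. A \emph{black-box group of size $n$} is a finite group whose elements have unique names of $n$ bits, given by at most $n$ generators and by oracles for multiplication and inversion. We assume that the values of $f$ also have $n$ bits. All algorithms may err with probability at most $1/3$.

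\begin{thm}\label{finite_thm}
There is a quantum algorithm which, given a nilpotent black-box group $G$ of size $n$ and class $c$ and a function hiding $H \leq G$, finds generators of $H$ in time $n^{O(c^2)}$. In particular, the hidden subgroup problem for finite nilpotent groups of bounded class is solvable in quantum polynomial time.
\end{thm}

The proof combines several coset states so that the last term of a central series acts trivially on their product, and then repeats this with the next term. In class two, \cite{ISS} achieves this by twisting the states with automorphisms that rescale the center. The iteration along a central series appears in \cite{II}, where the states are not twisted and one must find a zero-sum subsequence. That step is what confines \cite{II} to small primes, and in higher class the automorphisms of \cite{ISS} need not exist. Our main new step is to let the group of polynomial sequences in $G$ act in place of $G$. This group always has dilations, and they keep the hidden subgroup visible. The resulting equations are related to the diagonal systems of \cite{IS}. We solve them over any finite abelian group by an algorithmic version of Weyl differencing.

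Writing $\UT_k$ for the group of upper unitriangular $k \times k$ matrices, we obtain the following special case.

\begin{cor}
For fixed $k$, the hidden subgroup problem in $\UT_k(\F_q)$ and in $\UT_k(\Z/q\Z)$ is solvable in quantum time polynomial in $\log q$.
\end{cor}

In an infinite nilpotent group we write elements in Mal'cev coordinates, in binary. As in \cite{DP}, the norm $\|H\|_S$ of a subgroup is the least $r$ such that $H$ is generated by elements of word length at most $r$. Thus $\log \|H\|_S$ measures the length of the answer.

\begin{thm}\label{infinite_thm}
Let $N$ be a torsion-free, finitely generated nilpotent group with a finite generating subset $S$. There is a quantum algorithm which, given $n$ and a function hiding a subgroup $H \leq N$ with $\|H\|_S \leq 2^n$, finds generators of $H$ in time polynomial in $n$.
\end{thm}

The proof has two parts. We first determine the isolator of $H$ by climbing a maximal central series, where the bound of \cite{DP} keeps every intermediate object of polynomial size. Each step runs the method of Theorem \ref{finite_thm} in a large congruence quotient, on states that are only approximately invariant. We then find $H$ inside its isolator by Theorem \ref{finite_thm}. The passage to normalizers follows a reduction used for finite groups in \cite{ISS}, and lattice reduction is used to decode samples as in \cite{Kup25}.

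Section \ref{extensions} removes the assumption that $N$ is torsion-free, and Section \ref{open} lists two questions.

\section{Background and notation}

We write $\gamma_k(G)$ for the terms of the lower central series of a group or Lie algebra, and $\|\theta\|_\T$ for the distance from a real number $\theta$ to $\Z$. For a finite abelian group $A$, a \emph{polynomial map of degree at most $d$} is a map $\Z \to A$ of the form $p(t)=\sum_{l=1}^d \binom{t}{l} a_l$ with $a_l \in A$. In particular, $p(0)=0$.

\paragraph{Nilpotent groups}
A torsion-free, finitely generated nilpotent group is called an $\mathcal{F}$-group, and a central series is \emph{maximal} if all its factors are infinite cyclic. The standard facts below can be found in \cite[Chapters 5 and 6]{Segal}. Every $\mathcal F$-group embeds in some $\UT_k(\Z)$. Different systems of Mal'cev coordinates are related by polynomial maps, and the coordinates of an element are polynomially bounded by its word length. We also need the following result.

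\begin{prop}[{\cite[Proposition 3.4]{DP}}]\label{DP_prop}
Let $N$ be an $\mathcal F$-group with a finite generating subset $S$ and a maximal central series $\{N_i\}$. There are constants $C$ and $k$ such that $\|H \cap N_i\|_S \leq C \|H\|_S^k$ for all $H \leq N$ and all $i$.
\end{prop}

Fix $c$, and let $D$ be a common denominator for the coefficients of the Baker--Campbell--Hausdorff series up to degree $c$.

\begin{defn}
A \emph{Lie lattice} is a Lie ring $\Lambda \cong \Z^d$, nilpotent of class at most $c$, such that $[\Lambda,\Lambda] \subseteq D\Lambda$. We put $\Lambda_\Q = \Lambda \otimes \Q$.
\end{defn}

In any basis of $\Lambda$, the Baker--Campbell--Hausdorff product $x * y$ is given by polynomials with integer coefficients. It makes $\Lambda$ an $\mathcal F$-group in which the $m$-th power of $x$ is $mx$. Reduction modulo $m$ is a homomorphism onto a finite group $\Lambda/m\Lambda$ of class at most $c$. The multiples $m\Lambda$, the intersections of $\Lambda$ with subalgebras of $\Lambda_\Q$, and the images of $\Lambda$ in quotient algebras are again Lie lattices. By the Mal'cev correspondence, the rational span of a subgroup $H$ is a subalgebra, and each of its elements has a positive multiple in $H$.

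\paragraph{Polynomial sequences}
A \emph{filtration} of $G$ is a series $G=G_1 \geq \dots \geq G_{c+1}=1$ with $[G_a,G_b] \leq G_{a+b}$, where $G_k=1$ for $k>c$.

\begin{thm}[Lazard \cite{Lazard}, Leibman \cite{Leibman}; see also {\cite[\S 6]{GT}}]\label{leibman}
The maps $P : \Z \to G$ of the form
$$P(t)=g_1^{\binom t1} g_2^{\binom t2} \cdots g_c^{\binom tc}, \qquad g_l \in G_l,$$
form a group $\cP$ under pointwise multiplication.
\end{thm}

Let $\cP_k$ consist of the $P \in \cP$ with all values in $G_k$. These subgroups are normal and satisfy $[\cP,\cP_k] \leq \cP_{k+1}$. We call $\cA_k=\cP_k/\cP_{k+1}$ the $k$-th \emph{layer}. For $g \in G$ and $j \in \Z$, define $\ell_g(t)=g^t$ and $(\delta_jP)(t)=P(jt)$. Note that $\delta_j \ell_g = \ell_g^{\,j}$.

\begin{lemma}\label{layer_lemma}
Let $G$ be a finite group with a filtration.
\begin{enumerate}
\item[(i)] If $P \in \cP$ and $P(1),\dots,P(c) \in G_k$, then $P \in \cP_k$.
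\item[(ii)] The assignment $(g_1,\dots,g_k) \mapsto \prod_{l \leq k} g_l^{\binom tl}$ induces an isomorphism $(G_k/G_{k+1})^k \to \cA_k$.
\item[(iii)] Each $\delta_j$ is an endomorphism of $\cP$ that maps every $\cP_k$ into itself. For a character $\xi$ of $\cA_k$, the map $j \mapsto \xi \circ \delta_j$ is a polynomial map of degree at most $k$ into the dual group of $\cA_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Evaluating $P$ at $1,2,\dots,c$ in turn shows that $P(1),\dots,P(c) \in G_k$ if and only if all $g_l$ lie in $G_k$. This gives (i). It also gives (ii), since $G_k/G_{k+1}$ is abelian and $g_l \in G_{k+1}$ for $l>k$.

The polynomial $\binom{jt}{l}$ is integer valued, has degree $l$ in each variable, and vanishes when $jt=0$. Hence
\begin{equation}\label{binom}
\binom{jt}{l}=\sum_{1 \leq a,b \leq l} \beta_{l,a,b} \binom ja \binom tb, \qquad \beta_{l,a,b} \in \Z .
\end{equation}
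So $t \mapsto g^{\binom{jt}{l}}$ lies in $\cP$ for $g \in G_l$, and Theorem \ref{leibman} gives $\delta_j\cP \subseteq \cP$. Applying $\xi$ to these maps for $g \in G_k$ and $l \leq k$ proves the last claim.
\end{proof}

Suppose $x_1,\dots,x_s$ generate $G_k$ and $e$ is a multiple of the exponent of $G$. The maps $t \mapsto x_a^{\binom tl}$ with $l \leq k$ generate $\cA_k$, and we call them the \emph{standard generators}. We record a character of $\cA_k$ by its values on them, which form a vector in $(\Z/e\Z)^{sk}$. The coefficients of the map $j \mapsto \xi \circ \delta_j$ can then be computed from \eqref{binom}.

\paragraph{Algorithms}
The following tasks can be done in polynomial time, the first three on a quantum computer.
\begin{itemize}
\item Given $B$ and a function hiding $m\Z \leq \Z$ with $1 \leq m \leq B$, find $m$ \cite{Shor}. The time is polynomial in $\log B$.
\item Apply the Fourier transform of $\Z/e\Z$ \cite{Kitaev}.
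\item Given a solvable black-box group, compute its order and prepare the uniform superposition of its elements \cite{Watrous}.
\item Solve linear equations over $\Z$ and $\Z/e\Z$, and compute Hermite and Smith normal forms \cite{KB}.
\item Find an LLL-reduced basis of a lattice of rank $\sigma$ \cite{LLL}. The product of its lengths is at most $2^{\sigma^2}$ times the covolume, and its first vector is within a factor $2^{(\sigma-1)/2}$ of the shortest length.
\end{itemize}
The quantum routines reach error $\epsilon$ at an extra cost polynomial in $\log(1/\epsilon)$. Errors add, so we treat these routines as exact. Comparing orders tests membership in subgroups. We can therefore shorten any generating set in a solvable black-box group of size $n$ to at most $n$ elements, and compute normal closures and the lower central series. For an infinite group, we assume that the length of $f(x)$ is bounded by a fixed polynomial in the length of $x$.

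\section{Zero Sums of Polynomial Maps}

In this section $A=(\Z/e\Z)^s$ with $e \geq 2$, and $\lambda=s\lceil \log_2 e\rceil$. We are given polynomial maps $p_i(t)=\sum_{l=1}^d\binom tl a_{i,l}$ into $A$, and we want integers $t_i$, one of them equal to $1$, with $\sum_i p_i(t_i)=0$. The first lemma reduces this to linear problems without losing control of the size of the solution.

\begin{defn}
Let $B_1 \geq \dots \geq B_{d+1}=0$ be subgroups of $A$, given by generators. A \emph{$K$-packet} for this chain is a set $I$ of indices with two properties. First, $a_{i,l} \in B_l$ for all $i \in I$ and all $l$. Second, for each $l$ and each $b \in B_l$, we can find in polynomial time integers $|u_i| \leq K$ with $\sum_{i \in I} u_i a_{i,l} \equiv b \bmod B_{l+1}$.
\end{defn}

\begin{lemma}\label{switch_lemma}
Given $(2\lambda+1)^{d-1}$ disjoint $K$-packets and $b \in B_1$, we can find integers $|t_i| \leq K+d$, indexed by the union of the packets, with $\sum_i p_i(t_i)=b$. The time is polynomial in $d$, $\lambda$, $\log K$ and the number of indices.
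\end{lemma}
\begin{proof}
We use induction on $d$, the case $d=1$ being the definition of a packet. Let $d>1$. For every index in a packet we have
\begin{equation}\label{linear}
p_i(t) \equiv t\,a_{i,1} \mod B_2 .
\end{equation}
The maps
$$p_i'(t)=p_i(t+1)-p_i(t)-a_{i,1}=\sum_{l=1}^{d-1}\binom tl a_{i,l+1}$$
have degree at most $d-1$, and each given packet is a packet for them with respect to the chain $B_2 \geq \dots \geq B_{d+1}$.

Choose $s$ generators of $B_2$, and let $b_1,\dots,b_\lambda$ be their multiples by $2^\mu$ for $0 \leq \mu<\lceil\log_2 e\rceil$. Linear algebra and binary expansion write any element of $B_2$ as the sum of a subfamily of the $b_\nu$.

For each $\nu$ we build a \emph{switch}: two assignments on a set of indices whose values $\sum p_i(t_i)$ differ by exactly $b_\nu$. Take an unused packet $I_0$, and let $I$ be the union of $(2\lambda+1)^{d-2}$ further unused packets. By \eqref{linear}, we can find $|u_i| \leq K$ for $i \in I_0$ such that
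$$b'=b_\nu-\sum_{i \in I_0}p_i(u_i)-\sum_{i \in I}a_{i,1}$$
lies in $B_2$. By induction, we find $|v_i| \leq K+d-1$ with $\sum_{i \in I}p_i'(v_i)=b'$. The switch is \emph{off} when $t_i=0$ on $I_0$ and $t_i=v_i$ on $I$. It is \emph{on} when $t_i=u_i$ on $I_0$ and $t_i=v_i+1$ on $I$. Turning it on changes the sum by
$$\sum_{i \in I_0}p_i(u_i)+\sum_{i \in I}\left(p_i'(v_i)+a_{i,1}\right)=b_\nu .$$

Now set all switches off. Their total value lies in $B_1$, so by \eqref{linear} one more packet can be assigned so that the total is congruent to $b$ modulo $B_2$. Write the remaining difference as a sum of some of the $b_\nu$, and turn those switches on. Give all other indices the value $0$. The number of packets used is $\lambda\left((2\lambda+1)^{d-2}+1\right)+1 \leq (2\lambda+1)^{d-1}$. The recursive calls at each depth involve disjoint sets of indices, which gives the time bound.
\end{proof}

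For finite groups, we need a solution for every input, and its size does not matter.

\begin{prop}\label{worst_case}
Let $m=d\lambda(d\lambda+1)\left((2\lambda+1)^{d-1}+1\right)$. Given polynomial maps $p_1,\dots,p_m$ of degree at most $d$ into $A$, we can find in time polynomial in $m$ integers $|t_i| \leq e+d$, one of them equal to $1$, with $\sum_i p_i(t_i)=0$.
\end{prop}
\begin{proof}
To a set $I$ of indices attach the chain $B_l(I)=\langle a_{i,l'} : i \in I,\ l' \geq l\rangle$. The product $\prod_l |B_l(I)|$ is at most $2^{d\lambda}$, and it at least doubles whenever the chain grows. Hence a greedy search finds, in any nonempty $I$, a nonempty subset of at most $d\lambda$ indices with the same chain. Remove such a subset from $\{1,\dots,m\}$, then one from the remaining indices, and so on. We obtain at least $(d\lambda+1)((2\lambda+1)^{d-1}+1)$ disjoint sets whose chains decrease.

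The chain drops at most $d\lambda$ times, so $(2\lambda+1)^{d-1}+1$ of these sets have a common chain $\{B_l\}$. For each such set $I$, the elements $a_{i,l}$ with $i \in I$ generate $B_l$ modulo $B_{l+1}$. Thus $I$ is an $e$-packet. Choose an index $i_0$ in one of these sets and put $t_{i_0}=1$. Apply Lemma \ref{switch_lemma} to the other sets with $b=-p_{i_0}(1) \in B_1$, and let all remaining $t_i$ be $0$.
\end{proof}

For infinite groups, the solution must be small, but the input will be random.

\begin{prop}\label{random_case}
Fix integers $r,d \geq 1$ and a real number $0<\alpha<1$. There is a $\beta>0$ such that the following holds for all large primes $q$, with some $m=O((\log q)^{d-1})$. Let
$$p_i(t)=(t\,y_{i,1},\ t^2y_{i,2},\ \dots,\ t^dy_{i,d}), \qquad 1 \leq i \leq m,$$
where the $y_{i,l} \in \F_q^r$ are independent and uniform. With probability at least $1-q^{-\beta}$, we can find in time polynomial in $\log q$ integers $|t_i| \leq q^\alpha$ with $t_m=1$ and $\sum_i p_i(t_i)=0$.
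\end{prop}
\begin{proof}
Here $A=(\F_q^r)^d$. Let $B_l$ consist of the elements whose first $l-1$ components vanish. Then $a_{i,l} \in B_l$, and its $l$-th component is $l!\,y_{i,l}$. Fix an integer $\sigma>2r/\alpha$ and put $Z=q^{r/(\sigma+1)}$.

Consider a set $I$ of $\sigma$ indices and a value of $l$. The vectors $y_{i,l}$ with $i \in I$ fail to span $\F_q^r$ with probability at most $q^{r-\sigma}$. Let $\Omega \leq \Z^I$ be the lattice of relations among them. A nonzero integer vector with entries at most $Z$ in absolute value lies in $\Omega$ with probability $q^{-r}=Z^{-\sigma-1}$. So $\Omega$ contains such a vector with probability at most $3^\sigma/Z$.

Suppose neither event occurs. Then $\Omega$ has covolume $Z^{\sigma+1}$ and all its nonzero vectors are longer than $Z$. Hence every vector of an LLL-reduced basis has length at most $2^{\sigma^2}Z^2$. Given $y \in \F_q^r$, we solve $\sum_{i \in I} u_i\, l!\, y_{i,l}=y$ and reduce the solution modulo this basis. This gives $|u_i| \leq K$, where $K=\sigma 2^{\sigma^2}Z^2$. So if neither event occurs for any $l$, then $I$ is a $K$-packet. Moreover, $K+d \leq q^\alpha$ for large $q$.

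Take $m=\sigma(2\lambda+1)^{d-1}+1$ and divide the first $m-1$ indices into sets of size $\sigma$. All of them are $K$-packets with probability at least $1-q^{-\beta}$ for a suitable $\beta$. Now apply Lemma \ref{switch_lemma} with $b=-p_m(1)$.
\end{proof}

\section{Descent Along a Central Series and Applications}

Let $G$ be a finite group with a filtration $G_1 \geq \dots \geq G_{c+1}=1$. We assume that we have generators for each $G_k$ and a multiple $e$ of the exponent. A \emph{register} is a copy of $\ell^2(G)$, with the representation $\rho(g)|x\rangle=|xg^{-1}\rangle$. For $J \in \Z^\mu$, the formula
$$U_J(P)=\rho(P(J_1)) \otimes \dots \otimes \rho(P(J_\mu))$$
defines a unitary representation of $\cP$ on $\mu$ registers.

\begin{defn}
A \emph{block of level $k$} is a pair $(J,w)$, where $J \in \Z^\mu$ has $1,\dots,c$ among its entries and $w$ is a unit vector on $\mu$ registers that is fixed by $U_J(\cP_{k+1})$. The vector $J$ is stored classically.
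\end{defn}

We describe a procedure that outputs a character of $G/G_2$. It uses two subroutines. The \emph{source} prepares independent copies of a random unit vector $v \in \ell^2(G)$. The \emph{solver}, with parameters $m$ and $K$, takes characters $\xi_1,\dots,\xi_m$ of a layer $\cA_k$ with $k \geq 2$. It either fails or returns integers $|j_i| \leq K$, one of them equal to $1$, such that
\begin{equation}\label{solver}
\prod_{i=1}^m \xi_i \circ \delta_{j_i}=1 .
\end{equation}
The procedure is built from three operations.

\emph{Starting.} Take $c$ vectors from the source and put $J=(1,\dots,c)$. This is a block of level $c$.

\emph{Measuring.} Let $(J,w)$ have level $k$. For each standard generator $P$ of $\cA_k$, measure the eigenvalue of $U_J(P)$ by phase estimation over $\Z/e\Z$. Since $P^e=1$, this applies one of the spectral projections of $U_J(P)$, and these are linear combinations of powers of $U_J(P)$. The fixed space $V$ of $\cP_{k+1}$ is invariant under $\cP$, and on $V$ the operators $U_J(\cP_k)$ commute with all of $U_J(\cP)$. So the result is a character $\xi$ of $\cA_k$ and the normalized vector $\Pi_\xi w$, where $\Pi_\xi$ is the projection of $V$ onto the subspace on which $\cP_k$ acts by $\xi$. The outcome $\xi$ has probability $\|\Pi_\xi w\|^2$.

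\emph{Merging.} Take $m$ measured blocks $(J^{(i)},w_i)$ of level $k \geq 2$ with outcomes $\xi_i$, and run the solver. If it succeeds, put
$$J=(j_1J^{(1)},\dots,j_mJ^{(m)}), \qquad w=w_1 \otimes \dots \otimes w_m .$$
Then
\begin{equation}\label{merge}
U_J(P)=\bigotimes_{i=1}^m U_{J^{(i)}}(\delta_{j_i}P),
\end{equation}
so $\cP_k$ fixes $w$ by \eqref{solver}. Since some $j_i$ equals $1$, the pair $(J,w)$ is a block of level $k-1$.

The \emph{descent} starts $m^{c-1}$ blocks, and then measures and merges them in groups of $m$ until a single block of level $1$ remains. It measures that block and outputs the result $\chi$. We view $\chi$ as a character of $G/G_2 \cong \cA_1$ by setting $\chi(g)=\chi(\ell_g)$. The descent fails if some call of the solver fails. Apart from the subroutines, it takes a number of steps and group operations polynomial in $cm^{c-1}$, $\log e$, $\log K$, the length of the names of elements, and the number of generators.

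The next proposition says that the descent keeps the symmetries of the source and creates no new ones.

\begin{prop}\label{descent_prop}
\leavevmode
\begin{enumerate}
\item[(i)] Let $h \in G$ and $\varepsilon_0^2=\E\|\rho(h)v-v\|^2$. With the convention that $\chi=1$ when the descent fails,
$$\left(\E|\chi(h)-1|^2\right)^{1/2} \leq c^2(Km)^{c-1}\varepsilon_0 .$$
\item[(ii)] Let $P \in \cP_k$. Suppose there is a $t \in \{1,\dots,c\}$ such that $xP(t) \notin x'G_{k+1}$ whenever $x$ and $x'$ lie in the support of one vector of the source. Then the outcome $\xi$ of measuring a block of level $k$ satisfies $\E\,\xi(P)=0$, conditionally on everything that happened before this measurement.
\end{enumerate}
\end{prop}
\begin{proof}
For (i), define the \emph{defect} of a block to be $\|U_J(\ell_h)w-w\|$, or $0$ if its construction failed. We follow the $L^2$-norm of this random variable. For a starting block it is at most $(1+\dots+c)\varepsilon_0 \leq c^2\varepsilon_0$. Measuring does not change it, because $\Pi_\xi$ commutes with $U_J(\ell_h)$ on $V$ and therefore
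$$\sum_\xi\|U_J(\ell_h)\Pi_\xi w-\Pi_\xi w\|^2=\|U_J(\ell_h)w-w\|^2 .$$
By \eqref{merge} and the identity $\delta_j\ell_h=\ell_h^{\,j}$, the defect of a merged block is at most $K$ times the sum of the defects of its parts. So merging multiplies the $L^2$-norm by at most $Km$. After the last measurement, the defect equals $|\chi(h)-1|$.

For (ii), let $(J,w)$ be the block, and let $X_i \subseteq G$ be the support of the vector first placed in its $i$-th register. Every earlier measurement on these registers had level greater than $k$. It therefore applied a linear combination of right translations by elements of $G_{k+1}^{\,\mu}$. Hence $w$ is supported on $\prod_i X_iG_{k+1}$. Choose $i$ with $J_i=t$. The sets $X_iG_{k+1}$ and $X_iG_{k+1}P(t)^{-1}$ are disjoint by hypothesis, so $w$ and $U_J(P)w$ have disjoint supports. Thus $\E\,\xi(P)=\langle w,U_J(P)w\rangle=0$.
\end{proof}

\begin{Ex}
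Let $G=\UT_3(\F_p)$ with $p$ odd, and let $z$ generate the center. The layer $\cA_2$ is generated by $t \mapsto z^t$ and $t \mapsto z^{t^2}$, on which $\delta_j$ acts by $j$ and $j^2$. If one starts from single registers with central characters $y_i \in \F_p$, then \eqref{solver} becomes $\sum j_iy_i=\sum j_i^2y_i=0$. These are the equations of \cite{ISS}.
\end{Ex}

We give two applications. We use that a random character $\xi$ of a finite abelian group is uniform if $\E\,\xi(a)=0$ for every nontrivial element $a$, which is Fourier inversion.

\begin{prop}\label{sampling_prop}
Let $G$ be a nilpotent black-box group of size $n$ and class at most $c \leq n$, and let $f$ hide $H \leq G$. In time $n^{O(c^2)}$ we can sample a uniformly random character of $G/H\gamma_2(G)$, given by its values on the generators of $G$.
\end{prop}
\begin{proof}
Take $G_k=\gamma_k(G)$, with at most $n$ generators for each term, and $e=|G|$. The source prepares the uniform superposition on $G$, evaluates $f$, and measures the value. Thus $v$ is the uniform superposition on a coset $xH$. By Lemma \ref{layer_lemma}(iii), Proposition \ref{worst_case} provides a solver that never fails. Here $d \leq c$ and $\lambda \leq cn^2$, so $m=n^{O(c)}$, and the descent takes time $n^{O(c^2)}$.

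For $h \in H$ we have $\rho(h)v=v$, so $\chi(h)=1$ by Proposition \ref{descent_prop}(i). For $g \notin HG_2$, the hypothesis of Proposition \ref{descent_prop}(ii) holds with $k=1$, $P=\ell_g$ and $t=1$. Hence $\E\chi(g)=0$, and $\chi$ is uniform.
\end{proof}

The second application finds the direction of an infinite cyclic subgroup. Although $f$ does not descend to a congruence quotient, a long piece of a coset does embed there.

\begin{prop}\label{cyclic_prop}
Fix $c$, $d$ and $\epsilon>0$. Let $\Gamma$ be a Lie lattice of rank at most $d$, and let $f$ hide a subgroup $\Z X \leq \Gamma$, where either $X=0$ or $X \notin \gamma_2(\Gamma_\Q)$. Suppose the structure constants of $\Gamma$ and the coordinates of $X$ have absolute value at most $2^n$. Then we can find the subspace $\Q X$ in time polynomial in $n$, with error probability at most $\epsilon$.
\end{prop}
\begin{proof}
We may assume $\Gamma \neq 0$. Choose a basis of $\Gamma$ that contains a basis of each $\Gamma^{(k)}=\Gamma \cap \gamma_k(\Gamma_\Q)$. This increases $n$ at most polynomially. The \emph{weight} $w_a$ of the $a$-th basis vector is the largest $k$ for which it lies in $\Gamma^{(k)}$. Let $\bar x \in \Z^r$ be the vector of weight one coordinates of $x$. Then $x \mapsto \bar x$ is a group homomorphism, and $\bar X=0$ only if $X=0$.

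It suffices to find $\Q\bar X$. Indeed, if $\bar X=0$ we are done. If $r=1$, then $\Gamma$ has rank one and we are also done. Otherwise we repeat the procedure in $\Gamma \cap (\Q X+\gamma_2(\Gamma_\Q))$, which has smaller rank and satisfies the same hypotheses for a polynomially larger $n$. There are at most $d$ rounds.

\emph{The source.} Choose a prime $q$ with $2^{Cn} \leq q \leq 2^{Cn+1}$, where $C$ is a large constant. The implied constants in the estimates below do not depend on $C$. Let $G=\Gamma/q\Gamma$, filtered by the images $G_k$ of the $\Gamma^{(k)}$, and let $e=q$. Let $R$ be the largest power of $2$ not exceeding $q^{1/(2c)}$, and put
$$F=\{x \in \Gamma : 0 \leq x_a<R^{w_a} \text{ for all } a\}.$$
The box $F$ injects into $G$. The source prepares the uniform superposition on $F$, evaluates $f$, and measures the value. So $v$ is the uniform superposition on the image of a set $Y=(x*\Z X) \cap F$, which occurs with probability $|Y|/|F|$.

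The difference $(x*X)_a-x_a$ is a polynomial in the coordinates of $x$ and $X$ with coefficients of size $2^{O(n)}$. Each monomial has total weight at most $w_a$ and contains a coordinate of $X$. For $x \in F$, the difference is therefore at most $2^{O(n)}R^{w_a-1}$. It follows that
\begin{equation}\label{folner}
\E\|\rho(X)v-v\|^2 \leq \frac{2\,|\{x \in F : x*X \notin F\}|}{|F|} \leq \frac{2^{O(n)}}{R}.
\end{equation}

\emph{The solver.} Distinct points of $Y$ have distinct images in $[0,R)^r$, and hence distinct images in $G/G_2$. Let $k \geq 2$ and $P \in \cP_k \setminus \cP_{k+1}$. By Lemma \ref{layer_lemma}(i), there is a $t \in \{1,\dots,c\}$ with $P(t) \notin G_{k+1}$. If $xP(t) \in x'G_{k+1}$ for $x,x'$ in the support of $v$, then $x \equiv x'$ modulo $G_2$. This forces $x=x'$ and $P(t) \in G_{k+1}$, a contradiction. By Proposition \ref{descent_prop}(ii), the characters given to the solver are therefore independent and uniform.

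As $q>c$, the layer $\cA_k$ has an $\F_q$-basis consisting of the maps $t \mapsto t^lb$, where $1 \leq l \leq k$ and $b$ is a basis vector of weight $k$. The map $\delta_j$ multiplies such an element by $j^l$. So Proposition \ref{random_case} provides a solver with $K=q^{1/(16c^2)}$ and $m=(\log q)^{O(1)}$. Trivial layers need no equations, and surplus blocks receive the exponent $0$. The descent takes polynomial time and fails with probability at most $(\log q)^{O(1)}q^{-\beta}$.

\emph{The sample.} Write the output as $\chi(x)=\exp(2\pi i\,\theta \cdot \bar x)$ with $\theta \in \frac1q\Z^r$, and put $W=\lfloor q^{1/(16c)}\rfloor$. Proposition \ref{descent_prop}(i) and \eqref{folner} give
$$\left(\E|\chi(X)-1|^2\right)^{1/2} \leq 2^{O(n)}(\log q)^{O(1)}\,q^{\frac{1}{16c}-\frac{1}{4c}} \leq q^{-\frac1{8c}}$$
when $C$ is large. By Markov's inequality, outside an event of probability at most $q^{-1/(8c)}$ we have
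\begin{equation}\label{near}
\|\theta \cdot \bar X\|_\T \leq 1/W .
\end{equation}

Put $B=2^{r}(r+1)2^n$ and $T=\lfloor W/(2B)\rfloor$. Let $u \in \Z^r \setminus \Q\bar X$ have length at most $B$, and let $0<|\tau|<T$. Suppose $\bar x+\tau u \equiv \bar x' \bmod q$ with $x,x' \in Y$. The two sides differ by less than $R+W<q$ in each coordinate, so they are equal. Then $\tau u \in \Z\bar X$, which is false. Hence Proposition \ref{descent_prop}(ii), with $k=1$, shows that $\E\exp(2\pi i\,\tau\,\theta \cdot u)=0$ conditionally on the success of the descent. The Fej\'er kernel
$$\frac1T\Big|\sum_{\tau=0}^{T-1}\exp(2\pi i\,\tau\,\theta \cdot u)\Big|^2$$
thus has expectation $1$. It is at least $4T/\pi^2$ when $\|\theta \cdot u\|_\T \leq 1/(2T)$, so this inequality has probability at most $3/T$. Summing over $u$, we see that outside an event of probability $2^{O(n)}/W$,
\begin{equation}\label{far}
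\|\theta \cdot u\|_\T>B/W \quad \text{for all } u \in \Z^r \setminus \Q\bar X \text{ of length at most } B .
\end{equation}

\emph{Decoding.} Assume \eqref{near} and \eqref{far}. Compute the first vector of an LLL-reduced basis of the lattice
$$\left\{\left(u,\ W(\theta \cdot u-z)\right) : u \in \Z^r,\ z \in \Z\right\}.$$
Since $W>B$, a nonzero lattice vector of length at most $B$ has $u \neq 0$, and $u \in \Q\bar X$ by \eqref{far}. If $X=0$, there is no such vector. If $X \neq 0$, then \eqref{near} gives a nonzero lattice vector of length at most $(r+1)2^n$, so the computed vector has length at most $B$. In both cases we have determined $\Q\bar X$. For large $C$, the total error probability is at most $\epsilon/d$.
\end{proof}

\section{Proof of the main results}

\paragraph{Finite nilpotent groups}
We recall the statement.

\begin{repA}
There is a quantum algorithm which, given a nilpotent black-box group $G$ of size $n$ and class $c$ and a function hiding $H \leq G$, finds generators of $H$ in time $n^{O(c^2)}$.
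\end{repA}
\begin{proof}
Define $M_1=G$ and $M_{i+1}=H\gamma_2(M_i)$. We claim that $M_i \leq H\gamma_i(G)$. If this holds for $i$, then $\gamma_2(M_i) \leq \gamma_2(H)\gamma_{i+1}(G)$, because $\gamma_i(G)$ is central modulo $\gamma_{i+1}(G)$. The claim follows, and hence $M_{c+1}=H$.

Suppose we have generators $g_1,\dots,g_s$ of $M_i$ with $s \leq n$. The restriction of $f$ to $M_i$ hides $H$, so Proposition \ref{sampling_prop} lets us sample $3n$ independent uniform characters of $M_i/M_{i+1}$. Each of them separates a given element of $M_i \setminus M_{i+1}$ from $H$ with probability at least $1/2$. Their common kernel is therefore $M_{i+1}$, except with probability at most $2^n2^{-3n}$.

The vectors $u$ for which $g_1^{u_1}\cdots g_s^{u_s}$ lies in the common kernel are the solutions of a linear system modulo $|M_i|$. The products corresponding to generators of the solution group, together with $\gamma_2(M_i)$, generate the kernel. We shorten this generating set to at most $n$ elements and continue. After $c \leq n$ rounds we have $H$.
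\end{proof}

\paragraph{Finitely generated nilpotent groups}
We now turn to the second theorem.

\begin{repB}
Let $N$ be a torsion-free, finitely generated nilpotent group with a finite generating subset $S$. There is a quantum algorithm which, given $n$ and a function hiding a subgroup $H \leq N$ with $\|H\|_S \leq 2^n$, finds generators of $H$ in time polynomial in $n$.
\end{repB}
\begin{proof}
\emph{Step 1: reduction to a Lie lattice.} Embed $N$ in $\UT_k(\Z)$ with $k \geq 2$, and put $c=k-1$ and $\kappa=k!\,D$. Let $\Lambda$ be the set of strictly upper triangular matrices whose $(a,b)$ entry lies in $\kappa^{1-2(b-a)}\Z$. Then $[\Lambda,\Lambda] \subseteq \kappa\Lambda$, and $\Lambda$ contains $\log \UT_k(\Z)$. So $\Lambda$ is a Lie lattice with $N$ as a subgroup. Order its entries by distance from the diagonal. This gives coordinates $1,\dots,d$ such that the sets $\Lambda_i$, on which the first $i-1$ coordinates vanish, form a maximal central series. For $z \in \Lambda_i$, the elements $x*z$ and $x+z$ agree in the first $i$ coordinates.

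Let $d_i\Z$, with $d_i \geq 0$, be the group of $i$-th coordinates of elements of $N \cap \Lambda_i$. Whenever $d_i \neq 0$, fix an element of $N \cap \Lambda_i$ with $i$-th coordinate $d_i$. These elements form a Mal'cev basis of $N$. Given $x \in \Lambda$, multiply it on the right by their powers, in order, so that the $i$-th coordinate lies in $[0,d_i)$ whenever $d_i \neq 0$. The result $\pi(x)$ is the only element of $x*N$ with this property, as one sees from the first nonzero coordinate of the quotient of two such elements. The function
$$x \mapsto \left(\pi(x),\ f(\pi(x)^{-1}*x)\right)$$
is computable in polynomial time and hides $H$ in $\Lambda$. We may therefore assume that $N=\Lambda$.

Let $\mathfrak h$ be the rational span of $H$, and put
$$H_i=H \cap \Lambda_i, \qquad V_i=\mathfrak h \cap (\Lambda_i)_\Q, \qquad L_i=\Lambda \cap V_i .$$
Then $V_i$ is the span of $H_i$. By Proposition \ref{DP_prop}, whenever $V_i \neq V_{i+1}$ there is an element $z_i \in H_i \setminus \Lambda_{i+1}$ with coordinates of size $2^{O(n)}$. We will compute $V_i$ for $i=d+1,d,\dots,1$, starting from $V_{d+1}=0$.

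\emph{Step 2: given $V_i$, we find $m \geq 1$ with $mL_i \subseteq H$.} Compute a basis of $L_i$ in echelon form. It has one vector $Y_j$ with leading position $j$ for each $j \geq i$ with $V_j \neq V_{j+1}$. The subgroups $K_j=H_i*L_j$ descend from $K_i=L_i$ to $K_{d+1}=H_i$. Since $L_j/L_{j+1}$ is central in $L_i/L_{j+1}$, the subgroup $K_{j+1}$ is normal in $K_j$. The quotient is trivial if $V_j=V_{j+1}$, and is otherwise generated by $Y_j$. Let $o_j$ be its order. Modulo $L_{j+1}$, the element $z_j$ equals $tY_j$ for some $0<|t| \leq 2^{O(n)}$, so $o_j \leq 2^{O(n)}$.

The $o_j$-th power of an element of $K_j$ lies in $K_{j+1}$, and hence $(\prod_j o_j)L_i \subseteq H$. Thus the function $t \mapsto f(tY_j)$ hides a subgroup $m_j\Z$ with $1 \leq m_j \leq 2^{O(n)}$. We find each $m_j$ by Shor's algorithm. Since $o_j$ divides $m_j$, the integer $m=\prod_j m_j$ has the required property.

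\emph{Step 3: given $V_{i+1}$, we find $V_i$.} By Step 2, find $m$ with $mL_{i+1} \subseteq H$. By linear algebra, compute
$$\mathfrak n=\{y \in (\Lambda_i)_\Q : [y,V_{i+1}] \subseteq V_{i+1}\}.$$
This subalgebra contains $V_i$ and has $V_{i+1}$ as an ideal. Let $\Gamma_0=m(\Lambda \cap \mathfrak n)$, and let $\Gamma$ be its image in $\mathfrak n/V_{i+1}$. Both are Lie lattices. The projection $\Gamma_0 \to \Gamma$ is a group homomorphism with kernel $mL_{i+1} \subseteq H$. Hence $f$ induces a function on $\Gamma$ that hides the image $H'$ of $H \cap \Gamma_0$, and we can evaluate it by lifting a basis of $\Gamma$ to $\Gamma_0$.

The $i$-th coordinate induces a homomorphism $\Gamma \to \Z$ whose linear extension vanishes on $\gamma_2(\Gamma_\Q)$. It is injective on $H'$, since an element of $H \cap \Gamma_0$ with $i$-th coordinate zero lies in $V_{i+1}$. Therefore $H'=\Z X$, where $X=0$ or $X \notin \gamma_2(\Gamma_\Q)$. If $V_i=V_{i+1}$, then $X=0$. Otherwise $mz_i \in H \cap \Gamma_0$ maps to a nonzero integer multiple of $X$. In both cases $\Q X=V_i/V_{i+1}$, and the coordinates of $X$ have polynomially many bits, with a bound known in advance. Proposition \ref{cyclic_prop} now yields $V_i$.

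\emph{Step 4: we find $H$.} We now know $V_1=\mathfrak h$, and $H \leq L_1$. Step 2 gives $m$ with $mL_1 \subseteq H$. So $f$ induces a function that hides $H/mL_1$ in the finite group $L_1/mL_1$. This group has class at most $c$, its elements are named by their coordinates modulo $m$, and it is generated by the images of the $Y_j$. Theorem \ref{finite_thm} finds generators of $H/mL_1$. Their lifts, together with the elements $mY_j$, generate $H$.

The algorithm makes a bounded number of calls to its subroutines. Each call increases the bit length of the data at most polynomially, and its error probability can be made smaller than any given constant. This completes the proof.
\end{proof}

\section{Finite Extensions}\label{extensions}

A finitely generated nilpotent group has a finite normal subgroup with torsion-free quotient. We write its elements in normal form with respect to a fixed central series with cyclic factors, using binary exponents. Products and powers of normal forms can be computed in polynomial time \cite{MMNV}.

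\begin{cor}
Theorem \ref{infinite_thm} holds for every finitely generated nilpotent group $N$.
\end{cor}
\begin{proof}
Let $\widetilde N$ be the free nilpotent group on $S$ of the same class as $N$. It is torsion-free, and the projection $\phi : \widetilde N \to N$ can be evaluated in polynomial time. The function $f \circ \phi$ hides $\phi^{-1}(H)$. This subgroup has norm at most $\max\{\|H\|_S,\|\ker\phi\|_S\}$, and the second term is a constant. We apply Theorem \ref{infinite_thm} to $\widetilde N$ and project the generators to $N$.
\end{proof}

The separability bounds of \cite{DP} also pass to virtually nilpotent groups, but our algorithm does not. A subgroup of the dihedral group of order $2m$ pulls back to a subgroup of norm $O(m)$ in the infinite dihedral group. So Theorem \ref{infinite_thm} for that single virtually cyclic group would already solve the dihedral hidden subgroup problem in polynomial time.

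\section{Open questions}\label{open}

\paragraph{Dependence on the class}
Theorem \ref{finite_thm} gives quasipolynomial time when $c$ is at most a power of $\log n$, and time $2^{o(n)}$ when $c=o(\sqrt{n/\log n})$. We have not tried to optimize the exponent. A bound polynomial in both $c$ and $n$ would cover the dihedral $2$-groups, but there is room below that goal.

\begin{ques}
Can the hidden subgroup problem for nilpotent black-box groups of size $n$ and class $c$ be solved in time $C(c)\,n^{O(1)}$, with an exponent that does not depend on $c$?
\end{ques}

\paragraph{Polycyclic groups}
The descent relies on the fact that $j \mapsto \xi \circ \delta_j$ is a polynomial map. This comes from the unipotence of the action of $G$ on its abelian sections, and we have no replacement for it in other polycyclic groups.

\begin{ques}
Is there a polycyclic group that is not virtually nilpotent and whose hidden subgroup problem can be solved in time polynomial in the binary length of the generators of the hidden subgroup?
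\end{ques}

\end{document}
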